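\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\Res}{Res}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The FPU packet in the thermodynamic limit]{Persistence of the Fermi--Pasta--Ulam packet\\ in the thermodynamic limit}
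\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that long-wave solutions of the Fermi--Pasta--Ulam--Tsingou chain with energy $\eps$ per particle keep their energy at frequencies $O(\eps^{1/4})$ up to times $\eps^{-5/4+\delta}$, uniformly in the number $N$ of particles. For the Toda lattice this holds for all time, and we show that the width $\eps^{1/4}$ is attained. Earlier proofs of the persistence of this packet of modes required $\eps\lesssim N^{-4}$.

We view the chain as a perturbation of the Toda lattice and follow the Toda integrals along the perturbed flow. The main step is to show that every second integral in a suitable sequence is coercive, with constants that do not depend on $N$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The chain of oscillators
\begin{equation}\label{FPU}\tag{FPUT}
\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=V'(r_j)-V'(r_{j-1}),\qquad j\in\Z/N\Z,
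\end{equation}
was simulated by Fermi, Pasta, Ulam and Tsingou \cite{FPU} in order to observe the approach to equipartition. Here $p_j$ is the momentum of a particle and $r_j$ is the stretch of a spring. Contrary to expectations, the energy that they placed in the lowest Fourier mode stayed within a packet of low modes.

For statistical mechanics, the relevant question is whether this packet survives the thermodynamic limit, in which $N\to\infty$ at a fixed energy $\eps$ per particle. Heuristics and numerics indicate that it does, and that its width in frequency is $\eps^{1/4}$; see \cite{Shep,BGG,BLP,BenP}. The rigorous results \cite{BamP,BM}, however, require $\eps\lesssim N^{-4}$. Even for the integrable Toda lattice, the existence and stability of the packet at positive specific energy is stated as an open problem in \cite{BCMM}. We address this problem for both systems.

\subsection{Perturbations of the Toda lattice}

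The Toda lattice \cite{Toda} is \eqref{FPU} with the potential
\[
V_0(r)=e^{-r}+r-1 .
\]
We also study the following potentials, which agree with $V_0$ to third order.

\begin{definition}[Admissible potentials]\label{d:V}
A function $V\in C^\infty(\R)$ is \emph{admissible} if $V(0)=V'(0)=0$, $V''(0)=1$, $V'''(0)=-1$, and for some $\gamma\geq1$,
\begin{equation}\label{growth}
V(r)\gtrsim r^2+|r|^{2\gamma}\qtq{and} |V''(r)|\lesssim(1+|r|)^{2\gamma-2}.
\end{equation}
\end{definition}

Any values $V''(0)>0$ and $V'''(0)\neq0$ can be reduced to these by rescaling.

\begin{example}
The classical $\alpha+\beta$ potential $V(r)=\frac12r^2-\frac16r^3+br^4$ is admissible when $b>\frac1{72}$.
\end{example}

We write $u=(r,p)$, and denote the energy at the site $j$ by $H_j=\frac12p_j^2+V(r_j)$. All norms are normalized per particle:
\[
\av f=\frac1N\sum_{j=1}^N f_j,\qquad \|f\|_q=\av{|f|^q}^{1/q},\qquad (\nabla f)_j=f_{j+1}-f_j .
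\]

\begin{definition}[Long-wave data]\label{d:data}
Let $0<\eps\leq1$ and let $A=(A_n)_{n\geq1}$ be positive constants. A configuration $u$, of any period $N$, belongs to $\mc D(\eps,A)$ if $\av H=\eps$ and
\begin{equation}\label{data}
\|\nabla^nu\|_2^2\leq A_n\eps^{1+\frac n2},\qquad \av{H^n}\leq A_n\eps^n\qquad\text{for all }n\geq1 .
\end{equation}
\end{definition}

The first condition places the energy at frequencies $O(\eps^{1/4})$. The second says that it is not concentrated on a small fraction of the particles. Each estimate below involves only finitely many of the $A_n$.

\begin{example}
As in the original experiment, one may excite only the lowest mode: $r_j=0$ and $p_j=2\sqrt\eps\cos(2\pi j/N)$. This datum satisfies \eqref{data} with absolute constants for all $N\geq3\eps^{-1/4}$.
\end{example}

\begin{example}
In the spirit of \cite{BLP,BenP}, one may distribute a small specific energy among modes of frequency $O(\eps^{1/4})$, with independent uniform phases. Each $u_j$ is then sub-Gaussian of size $O(\sqrt\eps)$. By Markov's inequality, \eqref{data} holds with any prescribed probability less than one, for constants independent of $N$ and $\eps$.
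\end{example}

\subsection{Main results}

For $k\in\Z/N\Z$, set $\widehat f(k)=\frac1N\sum_jf_je^{-2\pi ijk/N}$. The frequency and the specific energy of the mode $k$ are
\[
\omega_k=2|\sin(\pi k/N)|\qtq{and}\mc E_k=\tfrac12\big(|\widehat r(k)|^2+|\widehat p(k)|^2\big),
\]
so that $\sum_k\omega_k^{2m}\mc E_k=\frac12\|\nabla^mu\|_2^2$. The potential $V_0$ grows only linearly at $+\infty$, so $r_j^2$ overstates the energy of a very long Toda spring. \emph{For the Toda lattice, we therefore define $\mc E_k$ with $\min\{r_j,1\}$ in place of $r_j$.} Our first theorem shows in particular that the springs affected by this carry a negligible amount of energy.

\begin{theorem}[Stability of the Toda packet]\label{t:toda}
Let $V=V_0$. For each integer $m\geq0$ there is $C=C(m,A)$ such that every solution with $u(0)\in\mc D(\eps,A)$ satisfies
\begin{equation}\label{packet}
\sum_k\omega_k^{2m}\mc E_k(t)\leq C\eps^{1+\frac m2}
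\end{equation}
and $\av{H(t)\un_{|u(t)|>1}}\leq C\eps^{1+\frac m2}$ for all $t\in\R$.
\end{theorem}

The constant does not depend on $N$. Estimate \eqref{packet} describes a packet of width $\eps^{1/4}$ whose tail decays faster than any power:
\[
\sum_{\omega_k\geq K\eps^{1/4}}\mc E_k(t)\leq C\eps K^{-2m}\qquad\text{for all }K>0 .
\]
Our second result is that the same packet persists for a long time without integrability.

\begin{theorem}[Metastability of the FPUT packet]\label{t:fpu}
Let $V$ be admissible, let $m\geq0$ be an integer, and let $0<\delta<1$. There are $\eps_0,C>0$, depending only on $V,m,\delta,A$, such that for $\eps\leq\eps_0$ every solution of \eqref{FPU} with $u(0)\in\mc D(\eps,A)$ satisfies \eqref{packet} for
\[
|t|\leq\eps^{-\frac54+\delta}.
\]
\end{theorem}

\begin{remark}
Nonlinearity and dispersion act on such waves on the Korteweg--de Vries (KdV) time scale $\eps^{-3/4}$, so Theorem~\ref{t:fpu} covers $\eps^{-1/2+\delta}$ units of this time. We do not reach the time $\eps^{-9/4}$ at which equipartition is observed numerically in \cite{BenP}. Nor do we prove that the tails are exponential, as they are in \cite{BM} for $\eps\lesssim N^{-4}$.
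\end{remark}

Finally, we show that the Toda packet does spread to the width $\eps^{1/4}$, however long the initial waves are. This applies in particular when only the frequency $\omega_1\simeq N^{-1}$ is excited at time zero.

\begin{theorem}[Formation of the Toda packet]\label{t:form}
Let $V=V_0$. There are $\eps_0,c>0$, depending only on $A$, with the following property. If $\eps\leq\eps_0$ and $u(0)\in\mc D(\eps,A)$ satisfies $\av r=\av p=0$ and $\|u(0)\|_\infty\leq1$, then
\[
\liminf_{T\to\infty}\frac1T\int_0^T\sum_{c\eps^{1/4}\leq\omega_k\leq c^{-1}\eps^{1/4}}\mc E_k(t)\,\dd t\geq c\eps .
\]
\end{theorem}

\subsection{Strategy of proof}

Our starting point is the work of Gassot and Laurens \cite{GL} on perturbations of the Benjamin--Ono equation; see also \cite{CFLOP}. They take conserved quantities of the integrable equation that are equivalent to Sobolev norms, and differentiate them along the perturbed flow. Only the perturbation contributes, and Gronwall's inequality then shows that orbits remain tight in frequency. Persistence of the packet is a tightness statement of the same kind, with the Toda lattice as the integrable model. Birkhoff coordinates, the other tool of \cite{GL}, are not suited to our regime: by \cite{BM}, uniform analytic bounds for them hold only when $\eps\lesssim N^{-4}$.

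In Section~\ref{s:int} we select Toda integrals $I_n$ whose quadratic part is $\frac12\|\nabla^nu\|_2^2$ and whose other terms respect the KdV scaling. These other terms are as large as the quadratic one and have no sign. They are usually absorbed using the total energy $N\eps$, which is unbounded here.

Section~\ref{s:coer} resolves this difficulty. We prove that for even $n\geq2$ and $\|u\|_\infty\leq1$,
\[
I_n(u)\simeq\|\nabla^nu\|_2^2+\|u\|_{n+2}^{n+2}\qquad\text{uniformly in }N .
\]
The sum rules for Jacobi matrices express the energy and $I_n$ as moments of one nonnegative spectral density. Up to a constant per cut, this density is subadditive when the chain is cut into pieces. Since the energy is exactly additive, the part of it that lies far from the spectral edges is \emph{super}additive, up to a small error. Every spatial concentration of energy therefore contributes a definite amount to $I_n$. Theorem~\ref{t:toda} follows in Section~\ref{s:toda}.

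In Section~\ref{s:fpu} we run the Gronwall argument for \eqref{FPU}, after adding a correction to $I_n$ that prevents a loss of derivatives. The resulting lifespan deteriorates only by a factor $N^{-5/(2n+4)}$. Taking $n$ large, we can treat chains whose length is any fixed power of $\eps^{-1}$, and longer chains reduce to these by a bound on the speed of propagation.

Theorem~\ref{t:form} is proved in Section~\ref{s:form} by means of virial identities, which are a discrete form of the div--curl relations of Murat and Tartar \cite{Tartar}.

\subsection{Earlier work on the FPUT problem}

Reviews of the rigorous theory can be found in \cite{BCMM,BCM}. The connection with KdV goes back to \cite{ZK}. It was justified in \cite{SW}, and recent refinements include \cite{KL1,KL2,HJ}. In such results the rescaled profile is kept bounded in a Sobolev space, which excludes a positive energy per particle. Bambusi and Ponno \cite{BamP} used KdV to control the packet for $\eps\simeq N^{-4}$ and times $O(N^3)$.

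The idea of comparing \eqref{FPU} with the Toda lattice is classical \cite{FFM,BCP}. The result closest to ours is that of Bambusi and Maspero \cite{BM}. For data in the first mode with $\eps\leq cN^{-4}$, they prove exponential localization of the energy, for all time in the Toda lattice and for times of order $\eps^{-1}$ in \eqref{FPU}.

In the thermodynamic limit, adiabatic invariants were obtained in \cite{MBC} and, from the Toda integrals, in \cite{GMMP}. These results reach times of about $\eps^{-1}$. They concern typical data for the Gibbs measure, whose energy is already spread over all frequencies.

On the spectral side, the sum rule for the energy is that of Killip and Simon \cite{KS}, and its higher-order versions are studied in \cite{NPVY}. Gagliardo--Nirenberg inequalities were used to estimate the nonlinear terms of higher-order sum rules in \cite{BSZ}.

\section{The Toda integrals}\label{s:int}

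Implicit constants may depend on $n$, but never on $N$. We will also work with finitely supported sequences on $\Z$, for which $\av f$ denotes $\sum_jf_j$. The two lemmas of this section apply to such sequences as well, as one sees by placing them in a long period.

\subsection{Interpolation inequalities}

For $n\geq2$, set
\[
\mc N_n(u)=\|\nabla^nu\|_2^2+\|u\|_{n+2}^{n+2}\qtq{and} s^{(n)}_j=\max_{0\leq m\leq n}|\nabla^mu_j|^{\frac1{m+2}} .
\]

\begin{lemma}\label{l:GN}
Let $0\leq m\leq n$ and $q_m=\frac{2n+4}{m+2}$. Then
\begin{equation}\label{GN}
\|\nabla^mu\|_{q_m}\lesssim\|u\|_{n+2}^{1-m/n}\|\nabla^nu\|_2^{m/n},\qtq{and hence}\av{(s^{(n)})^{2n+4}}\simeq\mc N_n(u).
\end{equation}
\end{lemma}

\begin{proof}
For real $f$ and $q\geq2$, summation by parts gives
\[
\av{|\nabla f|^q}\lesssim_q\big\langle|f_{j+1}|\,|\nabla^2f_j|\,(|\nabla f_j|+|\nabla f_{j+1}|)^{q-2}\big\rangle .
\]
Since $1/q_m$ is affine in $m$, H\"older's inequality shows that $x_m=\|\nabla^mu\|_{q_m}$ satisfies $x_m^2\lesssim x_{m-1}x_{m+1}$ for $0<m<n$. This implies the first estimate, which in turn gives $x_m^{q_m}\lesssim\mc N_n(u)$.
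\end{proof}

A \emph{monomial} of degree $d$ is a sequence $\prod_{i=1}^d(\nabla^{m_i}f_i)_{j+l_i}$, where $f_i\in\{r,p\}$ and the shifts $l_i$ are fixed. Its \emph{order} is $\max m_i$ and its \emph{weight} is $\sum(m_i+2)$. We will often use the Leibniz rule
\begin{equation}\label{leib}
\nabla^n(fg)_j=\sum_{l=0}^n\binom nl(\nabla^lf)_j(\nabla^{n-l}g)_{j+l}.
\end{equation}

\subsection{Construction of the integrals}

Let $a_j=e^{-r_j/2}$, and let $h_j=\frac12p_j^2+V_0(r_j)$ be the Toda energy density. Flaschka's Lax operator \cite{Fl} acts on $\ell^2(\Z)$ by
\[
(L_u\psi)_j=a_j\psi_{j+1}+a_{j-1}\psi_{j-1}+p_j\psi_j .
\]
For solutions of $L_u\psi=x\psi$, the vector $(\psi_j,a_{j-1}\psi_{j-1})$ is advanced by one site by the unimodular matrix
\begin{equation}\label{transfer}
M_j=\begin{pmatrix}e^{r_j/2}&0\\0&e^{-r_j/2}\end{pmatrix}\begin{pmatrix}1&-p_j\\0&1\end{pmatrix}\begin{pmatrix}x&-1\\1&0\end{pmatrix},
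\end{equation}
which depends only on $x$ and $u_j$. Along the Toda flow,
\[
\dot M_j=U_{j+1}M_j-M_jU_j,\qquad U_j=\begin{pmatrix}(p_j-x)/2&1\\-a_{j-1}^2&(x-p_j)/2\end{pmatrix}.
\]
In the periodic case, the eigenvalues of $M_N\cdots M_1$ are therefore conserved, and so is the spectrum of $L_u$.

We put $x=\zeta+\zeta^{-1}$ and $\psi_j=\zeta a_{j-1}e^{\sigma_j}\psi_{j-1}$. The equation $L_u\psi=x\psi$ becomes
\begin{equation}\label{ric}
e^{-\sigma_j}=1-\zeta p_j+\zeta^2\big(1-e^{\sigma_{j+1}-r_j}\big).
\end{equation}
For small $\zeta$, this has a unique small solution $\sigma(\zeta)\in\ell^\infty$, which is analytic in $\zeta$. By induction, the coefficient of $\zeta^m$ in $\sigma_j$ is a polynomial of degree at most $m$ in finitely many of the $p_{j+l},a_{j+l}$, and it vanishes at $u=0$. For $n\geq0$ we define
\[
w(\zeta)=\av{\tfrac12r-\sigma(\zeta)},\qquad P_n(\zeta)=(2-\zeta^2-\zeta^{-2})^{n+1},\qquad I_n(u)=\Res_{\zeta=0}P_n(\zeta)w(\zeta)\frac{\dd\zeta}\zeta .
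\]
Thus $I_n$ is the average of a local density that vanishes at $u=0$. This density is a multiple of $r_j$ plus a polynomial of degree at most $2n+2$ in the nearby $p$ and $a$. Expanding \eqref{ric} to second order gives $I_0=\av h$.

For periodic $u$, the number $\zeta^Ne^{-Nw(\zeta)}$ is an eigenvalue of $M_N\cdots M_1$. Hence \emph{every $I_n$ is conserved by the Toda flow}.

\subsection{Long-wave structure}

\begin{lemma}\label{l:struct}
For $n\geq2$,
\begin{equation}\label{struct}
I_n(u)=\tfrac12\|\nabla^nu\|_2^2+\av{\mc M}+\av{\mc R}.
\end{equation}
Here $\mc M$ is a fixed linear combination of monomials of degree at least $3$, weight $2n+4$ and order at most $n-1$. The remainder $\mc R_j$ is a fixed entire function of finitely many $u_{j+l}$ that vanishes to order $n+2$ at the origin.
\end{lemma}

\begin{proof}
With $E(y)=e^y-1-y$, equation \eqref{ric} reads
\begin{equation}\label{ric2}
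\sigma_j-\zeta^2\sigma_{j+1}=\zeta p_j-\zeta^2r_j+E(-\sigma_j)+\zeta^2E(\sigma_{j+1}-r_j).
\end{equation}
Whenever $\zeta^{2N}\neq1$, the implicit function theorem provides a solution for small $N$-periodic $u$, and this extends the definition of $w$. For $\zeta\neq0$ and $u$ small, $\zeta^Ne^{-Nw(\zeta)}$ and $\zeta^{-N}e^{-Nw(1/\zeta)}$ are distinct eigenvalues of the same unimodular matrix. It follows that
\begin{equation}\label{odd}
w(1/\zeta)=-w(\zeta).
\end{equation}

Expand $\sigma$ in powers of $u$, and evaluate the symmetric $d$-linear term on plane waves with frequencies $\theta=(\theta_1,\dots,\theta_d)$. By induction from \eqref{ric2}, its symbol does not depend on $N$ and is a finite sum of fractions. Each numerator is a polynomial in $\zeta$ and the $e^{i\theta_l}$. Each denominator is a product of at most $2d-1$ factors
\[
1-\zeta^2\exp\Big(i\sum_{l\in S}\theta_l\Big),\qquad S\subset\{1,\dots,d\}.
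\]
Indeed, a product of at least two lower-order terms has at most $2d-2$ such factors, and inverting the left side of \eqref{ric2} adds one.

Let $w_d(\zeta,\theta)$ be the resulting symbol for $w$, defined when $\sum\theta_l=0$. It satisfies \eqref{odd} for $\theta\in2\pi\mathbb Q^d$, and so for all $\theta$ by continuity. The rational form $P_nw_d\,\dd\zeta/\zeta$ is then invariant under $\zeta\mapsto1/\zeta$, and its residues at $0$ and $\infty$ agree. Hence the symbol $b_{n,d}(\theta)$ of the $d$-linear part of $I_n$ equals $-\frac12$ times the sum of the residues on the unit circle.

For $d=1$, the zeros of $P_n$ cancel the simple poles at $\pm1$, so $b_{n,1}=0$. For $d=2$ and $\theta_1\notin\pi\Z$, the only poles left on the circle are simple ones at $\zeta^2=e^{\pm i\theta_1}$. Thus $b_{n,2}=(2-2\cos\theta_1)^nb_{0,2}$. Since $I_0=\av h$, the quadratic part of $I_n$ is $\frac12\|\nabla^nu\|_2^2$.

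Now let $3\leq d\leq n+1$, and suppose that $|\theta|=\sum|\theta_l|$ is small. All the poles on the unit circle are enclosed by the two contours $|\zeta\mp1|=|\theta|$. On these contours, $P_n=O(|\theta|^{2n+2})$ and $w_d=O(|\theta|^{1-2d})$. Therefore
\[
b_{n,d}(\theta)=O(|\theta|^{2n+4-2d}).
\]
As $I_n$ has a local density, $b_{n,d}$ is a trigonometric polynomial in $\theta_1,\dots,\theta_{d-1}$. By this bound, it lies in the ideal generated by the products $\prod_l(e^{i\theta_l}-1)^{m_l}$ with $\sum m_l=2n+4-2d$. In other words, the part of $I_n$ of degree $d$ is the average of a combination of monomials of weight $2n+4$. Each contains at most $2n-2$ differences, so summation by parts reduces its order to at most $n-1$.

Finally, we take $\mc R$ to be the sum of the terms of degree at least $n+2$ in the Taylor series of the density.
\end{proof}

\section{Coercivity}\label{s:coer}

We separate the sites of large amplitude by setting
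\[
u^\flat=u\un_{|u|\leq1}\qtq{and}\mc B_n(u)=\av{(h+p^{2n+2}+a^{2n+2})\un_{|u|>1}} .
\]
This section is devoted to the following estimate.

\begin{theorem}\label{t:coer}
Let $n\geq2$ be even. For every periodic $u$,
\[
I_n(u)\simeq\mc N_n(u^\flat)+\mc B_n(u),
\]
with constants depending only on $n$.
\end{theorem}

Both sides are averages of local densities that vanish at $u=0$. It is thus enough to prove the estimate for finitely supported $u$: one then applies it to $k$ consecutive periods, divides by $kN$, and lets $k\to\infty$. For the rest of this section, $u$ is finitely supported.

\subsection{Sum rules}

We recall some standard facts from scattering theory; see \cite[Ch.~10]{Teschl}. The solution of $L_u\psi=(\zeta+\zeta^{-1})\psi$ that equals $\zeta^j$ for $j\gg0$ has the form $\alpha(\zeta)\zeta^j+\beta(\zeta)\zeta^{-j}$ for $j\ll0$. The function $(1-\zeta^2)\alpha(\zeta)$ is a real polynomial, and $\alpha(0)>0$. The zeros of $\alpha$ in the open unit disc are real and simple, and $\zeta+\zeta^{-1}$ maps them onto the eigenvalues of $L_u$ outside $[-2,2]$. On the unit circle, $|\alpha|^2=1+|\beta|^2$.

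Set $\kappa(x)=|x^2-4|^{1/2}$, and define the nonnegative function
\[
\Gamma_u(x)=\begin{cases}\frac1\pi\log|\alpha(e^{i\phi})|,&x=2\cos\phi\in(-2,2),\\
\#\{\text{eigenvalues of $L_u$ above }x\},&x>2,\\
\#\{\text{eigenvalues of $L_u$ below }x\},&x<-2 .\end{cases}
\]
The next lemma is the whole-line form of the sum rules of \cite{KS,NPVY}. We include the short proof.

\begin{lemma}\label{l:sum}
For even $n\geq0$, we have $I_n(u)=\int_\R\kappa^{2n+1}\Gamma_u\,\dd x$.
\end{lemma}

\begin{proof}
Multiplying the relations $\psi_j=\zeta a_{j-1}e^{\sigma_j}\psi_{j-1}$ over all $j$ gives $w=\log\alpha$ for small $\zeta$. The function $\alpha$ is the product of an outer function and finitely many Blaschke factors. By the Poisson representation, the outer function contributes
\[
\frac1{2\pi}\int_0^{2\pi}P_n(e^{i\phi})\log|\alpha(e^{i\phi})|\,\dd\phi=\int_{-2}^2\kappa^{2n+1}\Gamma_u\,\dd x
\]
to $I_n$. The Blaschke factor with zero $y$ has logarithm $\log|y|-\sum_{m\geq1}\frac1m(y^{-m}-y^m)\zeta^m$. Its contribution $Z(y)$ therefore satisfies $yZ'(y)=P_n(y)$ and $Z(\pm1)=0$, which gives
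\[
Z(y)=(-1)^n\int_2^{|y+1/y|}\kappa^{2n+1}\,\dd x .
\]
Summing over the zeros proves the claim.
\end{proof}

\begin{lemma}\label{l:Gamma}
For almost every $x$,
\begin{equation}\label{L1}
\kappa(x)\Gamma_u(x)\lesssim\sum_j\big(\sqrt{h_j}+h_j\big).
\end{equation}
Moreover, if the support of $u$ is covered by consecutive disjoint intervals $Q_1,\dots,Q_k$, then
\begin{equation}\label{subadd}
\Gamma_u(x)\leq\sum_{i=1}^k\big(\Gamma_{u\un_{Q_i}}(x)+2\big).
\end{equation}
\end{lemma}

\begin{proof}
First let $x=2\cos\phi$. We use the norm on $\mathbb C^2$ for which the vectors $(1,e^{\mp i\phi})$ are orthonormal. The last factor in \eqref{transfer} is then unitary. The product of the $M_j$ over any interval containing the support of $u$ has norm $|\alpha|+|\beta|$, which lies between $|\alpha|$ and $2|\alpha|$. Thus \eqref{subadd} follows from submultiplicativity of the norm.

The first two factors in \eqref{transfer} are exponentials of matrices of Euclidean norm $|r_j|/2$ and $|p_j|$. Our basis has condition number $O(1/\kappa)$. Hence $\log\|M_j\|\lesssim|u_j|/\kappa$, and \eqref{L1} follows from
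\begin{equation}\label{uh}
|u_j|+|a_j-1|\lesssim\sqrt{h_j}+h_j .
\end{equation}

Now let $x>2$; the case $x<-2$ is identical. We have $L_u\leq L_0+Y$, where $Y$ is multiplication by $|p_j|+|a_j-1|+|a_{j-1}-1|$. The Birman--Schwinger principle gives
\[
\Gamma_u(x)\leq\tr\big\{Y^{1/2}(x-L_0)^{-1}Y^{1/2}\big\}=\kappa^{-1}\sum_jY_j ,
\]
and so \eqref{uh} yields \eqref{L1}.

To prove \eqref{subadd}, we remove from $L_u$ the $k+1$ bonds at the ends of the intervals. Each removal is a perturbation with one positive and one negative eigenvalue, so it changes the number of eigenvalues above $x$ by at most one. What remains is the direct sum of two free half-line operators and of the compressions of $L_{u\un_{Q_i}}$ to $Q_i$. The min-max principle completes the proof.
\end{proof}

\subsection{Concentration of energy}

For an interval $Q$ with $|Q|$ sites, let $h(Q)=\sum_{j\in Q}h_j$. Given a constant $K$, we call $Q$ \emph{$\lambda$-heavy} if
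\[
|Q|\leq\lambda^{-1}\qtq{and} h(Q)\geq K\lambda^3 .
\]
Let $S_\lambda$ be the union of all $\lambda$-heavy intervals.

\begin{proposition}\label{p:heavy}
There are absolute constants $K,\lambda_0>0$ such that for $0<\lambda\leq\lambda_0$,
\begin{equation}\label{heavy}
\sum_{j\in S_\lambda}h_j\leq8\int_{\kappa>\lambda}\kappa\,\Gamma_u\,\dd x .
\end{equation}
Consequently, for even $n\geq2$,
\begin{equation}\label{heavy2}
\sum_{\lambda\in2^\Z,\ \lambda\leq\lambda_0}\lambda^{2n}\sum_{j\in S_\lambda}h_j\lesssim I_n(u).
\end{equation}
\end{proposition}

\begin{proof}
Let $E_<(u)$ and $E_>(u)$ be the integrals of $\kappa\Gamma_u$ over $\{\kappa\leq\lambda\}$ and $\{\kappa>\lambda\}$. Both are nonnegative, and Lemma~\ref{l:sum} with $n=0$ gives
\[
E_<(u)+E_>(u)=\sum_jh_j .
\]
The set $\{\kappa\leq\lambda\}$ has measure $O(\lambda^2)$. Integrating \eqref{subadd} over it, we get $E_<(u)\leq\sum_i(E_<(u\un_{Q_i})+C\lambda^3)$. As the total energy is additive, this is equivalent to
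\begin{equation}\label{super}
E_>(u)\geq\sum_{i=1}^k\big(E_>(u\un_{Q_i})-C\lambda^3\big).
\end{equation}

If $Q$ is $\lambda$-heavy, then \eqref{L1} and Cauchy--Schwarz give
\[
E_<(u\un_Q)\lesssim\lambda^{3/2}h(Q)^{1/2}+\lambda^2h(Q)\leq(K^{-1/2}+\lambda_0^2)h(Q).
\]
For $K$ large and $\lambda_0$ small, we deduce that $E_>(u\un_Q)\geq\frac12h(Q)$.

Consider a family $\mc F$ of $l\geq1$ disjoint heavy intervals. We complete it to a cover of the support of $u$ by at most $2l+1\leq3l$ consecutive intervals, and use only $E_>\geq0$ on the added ones. If $K\geq12C$, then \eqref{super} gives
\[
E_>(u)\geq\sum_{Q\in\mc F}\big(\tfrac12h(Q)-3C\lambda^3\big)\geq\tfrac14\sum_{Q\in\mc F}h(Q).
\]
A minimal cover of the finite set $S_\lambda$ by heavy intervals splits into two disjoint families, so \eqref{heavy} follows. To obtain \eqref{heavy2}, we multiply by $\lambda^{2n}$, sum the geometric series over $\lambda<\kappa$, and apply Lemma~\ref{l:sum}.
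\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:coer}]
Assume first that $\|u\|_\infty\leq1$, so that $h_j\simeq|u_j|^2$. Consider a monomial in \eqref{struct} containing $D$ differences in total. By H\"older's inequality and \eqref{GN}, its average is at most
\[
C\big(\|\nabla^nu\|_2^2\big)^{\frac D{2n}}\big(\|u\|_{n+2}^{n+2}\big)^{1-\frac D{2n}} .
\]
Since $D\leq2n-2$, Young's inequality yields
\begin{equation}\label{easy}
I_n(u)\lesssim\mc N_n(u)\lesssim I_n(u)+\|u\|_{n+2}^{n+2}.
\end{equation}

It remains to control the last term. Let $0<\vartheta<1$. For a site $j$ with $u_j\neq0$, put $y=|u_j|^{1/2}\leq1$ and $\ell=\lfloor\vartheta/y\rfloor$. We distinguish two cases.

Suppose that $\sum_{j\leq i<j+\ell}|\nabla u_i|>y^2/2$. Then the Hardy--Littlewood maximal function of $\nabla u$ at $j$ is at least $y^3/(2\vartheta)$. Note that $|u_j|^{n+2}=(y^3)^{q_1}$. By the maximal inequality and \eqref{GN}, such sites contribute at most $C\vartheta^{q_1}\mc N_n(u)$ to $\|u\|_{n+2}^{n+2}$.

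Otherwise, $|u_i|\geq y^2/2$ throughout $Q=[j,j+\ell]$. We have $\vartheta/y\leq|Q|\leq2/y$, and so $h(Q)\gtrsim\vartheta y^3$. Thus $Q$ is $\lambda$-heavy for some dyadic $\lambda\leq\lambda_0$ with $\lambda\simeq_\vartheta y$, and $|u_j|^{n+2}\lesssim_\vartheta\lambda^{2n}h_j$. By \eqref{heavy2}, such sites contribute at most $C_\vartheta I_n(u)$.

Inserting both bounds in \eqref{easy} and choosing $\vartheta$ small, we conclude that $I_n(u)\simeq\mc N_n(u)$ when $\|u\|_\infty\leq1$.

Now let $u$ be arbitrary. We have $1+|r_j|\lesssim h_j$ when $|u_j|>1$, so the form of the density of $I_n$ shows that
\[
|I_n(u)-I_n(u^\flat)|\lesssim\mc B_n(u).
\]
It therefore suffices to prove $\mc B_n(u)\lesssim I_n(u)$. For a fixed small $\lambda$, every single site with $|u_j|>1$ is a $\lambda$-heavy interval. Hence $\av{h\un_{|u|>1}}\lesssim I_n(u)$ by \eqref{heavy2}.

Next, consider the convex function $\Psi(x)=\int_2^{\max\{|x|,2\}}\kappa^{2n+1}$. By Lemma~\ref{l:sum} and Jensen's inequality, every orthonormal family $(\varphi_i)$ in $\ell^2(\Z)$ satisfies
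\[
\sum_i\Psi\big((\varphi_i,L_u\varphi_i)_{\ell^2}\big)\leq\tr\Psi(L_u)\leq I_n(u).
\]
We apply this to the standard basis $(\mathbf e_j)$, and to the vectors $(\mathbf e_j\pm\mathbf e_{j+1})/\sqrt2$ with $j$ of fixed parity. For the latter, the quadratic form equals $\frac12(p_j+p_{j+1})\pm a_j$, and one of these two numbers has modulus at least $a_j$. Thus $\av{\Psi(p)+\Psi(a)}\leq3I_n(u)$. As $x^{2n+2}\lesssim1+\Psi(x)$, this gives $\mc B_n(u)\lesssim I_n(u)$.
\end{proof}

\section{Stability for the Toda lattice}\label{s:toda}

From now on, $u$ is periodic and $\mu=\eps^{1/4}$.

\begin{proof}[Proof of Theorem~\ref{t:toda}]
Let $n\geq2$ be even. At sites where $|u|>1$, each of $|u|^2$, $h$, $p^{2n+2}$ and $a^{2n+2}$ is $O(h^{n+1})$. So at time zero, \eqref{data} gives
\[
\mc N_n(u^\flat)+\mc B_n(u)\lesssim\|\nabla^nu\|_2^2+\av{h^{1+n/2}}+\av{h^{n+1}}\lesssim\mu^{2n+4}.
\]
By Theorem~\ref{t:coer} and the conservation of $I_n$,
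\begin{equation}\label{alltime}
\mc N_n(u^\flat(t))+\mc B_n(u(t))\lesssim\mu^{2n+4}\qquad\text{for all }t\in\R .
\end{equation}
The sequence $\bar u=(\min\{r,1\},p)$ satisfies $|\bar u-u^\flat|^2\lesssim h\un_{|u|>1}$. Both claims for $m=n$ now follow from \eqref{alltime}. The case $m=0$ follows from $|\bar u|^2\lesssim h$ and conservation of energy, and odd $m$ by interpolation.
\end{proof}

\section{Metastability for the FPUT chain}\label{s:fpu}

Let $V$ be admissible and set $W=V'-V_0'$, so that $W(r)=O(r^3)$ near zero. Writing $(\nabla_-f)_j=f_j-f_{j-1}$, the vector field of \eqref{FPU} is that of the Toda lattice plus $(0,\nabla_-W(r))$. Solutions are global by conservation of energy.

\subsection{Growth of the Toda integrals}

The perturbation changes the speed of sound, which would cost one derivative in the estimate for $I_n$. To compensate, we use
\[
\wt I_n(u)=I_n(u)+\tfrac12\av{W'(r)(\nabla^nr)^2}.
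\]

\begin{lemma}\label{l:dot}
Let $n\geq2$ and $s=s^{(n)}$. At any time when $\|s\|_\infty\leq1$, a solution of \eqref{FPU} satisfies
\[
\Big|\frac{\dd}{\dd t}\wt I_n(u)\Big|\lesssim\|s\|_\infty^5\,\mc N_n(u).
\]
\end{lemma}

\begin{proof}
We write $O(s^k)$ for a sequence bounded at $j$ by $C\max_{|i-j|\leq C}s_i^k$. We claim that
\begin{gather}
\nabla^mW(r)=O(s^{m+6})\qquad\text{for }0\leq m\leq n,\label{W1}\\
\nabla_-\big(\nabla^nW(r)-W'(r)\nabla^nr\big)=O(s^{n+7}).\label{W2}
\end{gather}
A Taylor remainder of sufficiently high order satisfies these bounds trivially, so we may assume that $W(r)=r^k$ with $k\geq3$. Then \eqref{W1} follows from \eqref{leib}.

For \eqref{W2}, we expand $\nabla^n(r^k)$ by \eqref{leib} into monomials of weight $n+2k$. Those of order at most $n-1$ are $O(s^{n+7})$ after one more difference. There are $k$ others, each equal to $(\nabla^nr)_j$ times a product of $k-1$ shifts of $r$. Such a product is $r_j^{k-1}+O(s^{2k-1})$. These terms therefore add up to $W'(r)\nabla^nr+O(s^{n+7})$, which proves \eqref{W2}.

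The Toda vector field annihilates $I_n$. To differentiate \eqref{struct}, we thus only need to vary $p$ in the direction $\nabla_-W(r)$. The quadratic term and the correction together contribute
\[
\big\langle\nabla^np\cdot\nabla_-\big(\nabla^nW(r)-W'(r)\nabla^nr\big)\big\rangle+\tfrac12\av{W''(r)\,\nabla p\,(\nabla^nr)^2}.
\]
Both densities are $O(s^{2n+9})$. In $\mc M$, a factor $\nabla^mp$ with $m\leq n-1$ is replaced by a shift of $\nabla^{m+1}W(r)$, which gains five powers of $s$ by \eqref{W1}. The contribution of $\mc R$ is $O(s^{2n+2})\,O(s^7)$. Hence the derivative is $O(\av{s^{2n+9}})$, and \eqref{GN} finishes the proof.
\end{proof}

\begin{proposition}\label{p:short}
Let $n\geq2$ be even. There are $c,C>0$, depending only on $n$ and $V$, such that if
\[
\nu:=\big(N\mc N_n(u(0))\big)^{\frac1{2n+4}}\leq c,
\]
then for $|t|\leq c\nu^{-5}$ we have $\|u(t)\|_\infty\leq\frac12$ and
\[
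\mc N_m(u(t))\leq C\mc N_m(u(0))\qquad\text{for all even }2\leq m\leq n .
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{t:coer}, there is $0<c_0\leq\frac12$ such that $\wt I_m\simeq\mc N_m$ for all these $m$ whenever $\|s^{(n)}\|_\infty\leq c_0$. Suppose that $\|s^{(n)}\|_\infty\leq\Lambda\nu\leq c_0$ on a time interval containing zero, on which $|t|\leq(\Lambda\nu)^{-5}$. Since $s^{(m)}\leq s^{(n)}$, Lemma~\ref{l:dot} and Gronwall's inequality give $\mc N_m(u(t))\leq C\mc N_m(u(0))$ on this interval, with $C$ independent of $\Lambda$. In particular,
\[
\|s^{(n)}(t)\|_\infty^{2n+4}\leq N\av{s^{(n)}(t)^{2n+4}}\lesssim\nu^{2n+4}.
\]
For $\Lambda$ large this improves the assumed bound, which also holds at $t=0$ by \eqref{GN}. A continuity argument concludes the proof.
\end{proof}

\subsection{Long chains}

\begin{proof}[Proof of Theorem~\ref{t:fpu}]
By \eqref{growth} we have $|u|^2\lesssim H$, which settles the case $m=0$. By interpolation, we may assume that $m\geq2$ is even. Set
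\[
T=\mu^{-5+4\delta},\qquad\eta=\mu^{2m+4},\qquad B=\mu^{-5}\eta^{-1},\qquad R=\lceil C_0\mu^{-5}B^{\gamma-1}\rceil,
\]
where $C_0=C_0(V)$ is a large constant. Our goal is to show that $\|\nabla^mu(t)\|_2^2\lesssim\eta$ for $|t|\leq T$. The quantity $R\eta^{-2}$ is bounded by a fixed power of $\mu^{-1}$, so we can fix an even $n\geq m$ such that
\begin{equation}\label{choice}
(R\eta^{-2})^{\frac1{2n+4}}\lesssim\mu^{-\delta/2}.
\end{equation}
Let $s=s^{(n)}(0)$. By \eqref{data} and \eqref{GN},
\begin{equation}\label{s0}
\av{(\mu+s)^{2n+4}}\lesssim\mu^{2n+4}.
\end{equation}

Replacing the period by one of its multiples changes no average, so we may assume that $7R$ divides $N$. We cut the chain into blocks $Q$ of $R$ sites, and write $kQ$ for the concentric block of $kR$ sites. Call $Q$ \emph{good} if
\[
\frac1R\sum_{j\in7Q}(\mu+s_j)^{2n+4}\leq\eta^{-2}\mu^{2n+4}\qtq{and}\sup_{|t|\leq T}\,\max_{j\in7Q}|r_j(t)|\leq B,
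\]
and \emph{bad} otherwise.

\emph{Step 1: bad blocks are rare.} By \eqref{growth}, we have $|r_j|^{\gamma+1}\lesssim H_j$ and
\[
\big|\tfrac{\dd}{\dd t}|r_j|^{\gamma+1}\big|\lesssim|r_j|^\gamma|\nabla p_j|\lesssim H_j+H_{j+1}.
\]
Conservation of energy gives $\av{\sup_{|t|\leq T}|r|^{\gamma+1}}\lesssim T$. Together with \eqref{s0} and Markov's inequality, this shows that the fraction of bad blocks is at most
\begin{equation}\label{rare}
C\big(\eta^2+RTB^{-\gamma-1}\big)\lesssim\eta^2 .
\end{equation}

\emph{Step 2: good blocks.} Let $Q$ be good. Choose a cutoff $\chi$ that equals one on $3Q$, is supported in $5Q$, and satisfies $|\nabla^l\chi|\lesssim R^{-l}\leq\mu^l$. Let $u^Q$ be the $7R$-periodic solution of \eqref{FPU} that initially equals $\chi u(0)$ on $7Q$. By \eqref{leib},
\begin{equation}\label{cut}
\mc N_l(u^Q(0))\lesssim\frac1R\sum_{j\in7Q}(\mu+s_j)^{2l+4}\qquad\text{for }2\leq l\leq n .
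\end{equation}
In view of \eqref{choice}, the parameter $\nu$ associated with $u^Q$ is $O(\mu^{1-\delta/2})$. For small $\eps$, Proposition~\ref{p:short} therefore applies to $u^Q$ on all of $[-T,T]$.

We compare $u$ with $u^Q$, say for $t\geq0$. Let $d_l(t)$ be the maximum of $|r_j(t)-r^Q_j(t)|$ over the sites within distance $l$ of $Q$. Both sequences solve $\ddot r=\nabla\nabla_-V'(r)$ and are bounded by $B$ on $7Q$, and the data agree on $3Q$. By \eqref{growth}, there is $C_1=C_1(V)$ such that
\[
d_l(t)\leq C_1B^{2\gamma-2}\int_0^t(t-\tau)\,d_{l+1}(\tau)\,\dd\tau\qquad\text{for }l<R .
\]
We iterate this $k=R-m-2\geq R/2$ times. If $C_0$ is large enough, then
\[
d_{m+2}(t)\leq2B\,\frac{(C_1B^{2\gamma-2}T^2)^k}{(2k)!}\leq2B\,2^{-k}.
\]
This is smaller than any power of $\mu$. Integrating the equation for $p$, we conclude that for $|t|\leq T$,
\begin{equation}\label{close}
|u_j-u_j^Q|\leq\eta\qtq{and}|u_j|\leq1\qquad\text{within distance $m+1$ of }Q .
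\end{equation}
Proposition~\ref{p:short} and \eqref{cut} now give
\[
\sum_{j\in Q}|\nabla^mu_j(t)|^2\lesssim R\,\mc N_m(u^Q(0))+R\eta^2\lesssim\sum_{j\in7Q}(\mu+s_j)^{2m+4}.
\]
By \eqref{s0} and H\"older's inequality, the sum over all good blocks is $O(N\eta)$.

\emph{Step 3: bad blocks.} Let $\Omega$ be the union of the bad blocks. By \eqref{rare}, it consists of $O(N\eta^2/R)$ blocks. The energy satisfies
\[
\dot H_j=p_{j+1}V'(r_j)-p_jV'(r_{j-1}),
\]
and by \eqref{close} the flux through each boundary point of $\Omega$ is $O(1)$. Using Cauchy--Schwarz at time zero and $T\leq R$, we obtain
\[
\sum_{j\in\Omega}H_j(t)\lesssim N\eta\,\av{H(0)^2}^{1/2}+TN\eta^2/R\lesssim N\eta .
\]
Since $|u|\leq1$ outside $\Omega$, it follows that $\sum_{j\in\Omega}|\nabla^mu_j(t)|^2\lesssim N\eta+|\Omega|\lesssim N\eta$. Together with Step~2, this proves the theorem.
\end{proof}

\section{Formation of the packet}\label{s:form}

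We return to the Toda lattice and prove Theorem~\ref{t:form}. Write $v=V_0'(r)=1-e^{-r}$ and $\wt f_j=\frac12(f_j+f_{j-1})$. Then
\[
\dot r=\nabla p,\qquad\dot p=\nabla_-v,\qquad\dot v=(1-v)\nabla p .
\]
Direct differentiation verifies the local conservation law $\dot\rho=\nabla_-J^\rho$ for each of the following five densities $\rho$:
\begin{align*}
&\wt r_j, &J^{\wt r}_j&=\tfrac12(p_j+p_{j+1}),\\
&p_j, &J^p_j&=v_j,\\
&\mathsf e_j=\tfrac12p_j^2+\tfrac12\big(V_0(r_j)+V_0(r_{j-1})\big), &J^{\mathsf e}_j&=\tfrac12(p_j+p_{j+1})v_j,\\
&\mathsf f_j=p_j\wt v_j-\tfrac16p_j^3, &J^{\mathsf f}_j&=\tfrac12v_j^2+\tfrac12(1-v_j)p_jp_{j+1},
\end{align*}
and
\begin{align*}
\mathsf g_j&=\tfrac12(\nabla p_j)^2+\tfrac12(\nabla_-v_j)^2+v_j(p_j^2+p_jp_{j+1}+p_{j+1}^2)+3(r_j-v_j-\tfrac12v_j^2)-\tfrac14p_j^4,\\
J^{\mathsf g}_j&=\nabla p_j\,\nabla v_j+(1-v_j)p_{j+1}^3+v_j^2\,\nabla p_j+v_jv_{j+1}(p_j+2p_{j+1}).
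\end{align*}
For two such densities, define
\[
D(\rho,\rho')=\Cov(\wt J^\rho,\rho')-\Cov(\rho,\wt J^{\rho'}),\qtq{where}\Cov(f,g)=\av{fg}-\av f\av g .
\]

\begin{lemma}[Virial identities]\label{l:virial}
Along any periodic Toda solution,
\[
\frac1T\int_0^TD(\rho,\rho')\,\dd t\to0\qquad\text{as }T\to\infty .
\]
\end{lemma}

\begin{proof}
Let $\Phi$ be the sequence of mean zero with $\nabla_-\Phi=\rho-\av\rho$. Then $\dot\Phi=J^\rho-\av{J^\rho}$, and summation by parts gives $\frac{\dd}{\dd t}\av{\wt\Phi\rho'}=D(\rho,\rho')$. For fixed $N$ the orbit is bounded, by conservation of energy, and hence so is $\av{\wt\Phi\rho'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:form}]
The norm of $L_u$ is conserved and $\|u(0)\|_\infty\leq1$. Thus $p$, $v$ and all five currents are bounded by absolute constants, while the densities grow at most linearly in $r$. By \eqref{alltime} with $n=4$, replacing $u$ by $u^\flat$ changes each average occurring in $D(\rho,\rho')$ by $O(\mu^{12})$. We make this replacement in the computations below, after using the exact relations
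\[
\av r=\av p=0,\qquad\av{\mathsf e}=\eps,\qquad\av v=-\av{V_0(r)} .
\]

For functions of time, write $X\approx Y$ if $|X-Y|\lesssim\mu^9+\mu^5\|\nabla u^\flat\|_2$. By \eqref{alltime} and \eqref{GN}, we have $\|\nabla^mu^\flat\|_q\lesssim_{m,q}\mu^{m+2}$ for all $m$ and all finite $q$. Hence terms of weight at least $9$, including Taylor remainders, have average $\approx0$. The same holds for cubic monomials of weight $8$: after a summation by parts, they are bounded by $\|u^\flat\|_4\|\nabla u^\flat\|_4\|\nabla u^\flat\|_2$.

In terms of weight $8$ we may therefore ignore shifts and differences, and replace $v$ by $r$. This gives
\begin{align}
\eps D(\wt r,p)&\approx\eps\av{p^2-r^2},\label{D1}\\
D(p,\mathsf g)&\approx\av{r(r^3+3rp^2)-p(p^3+3r^2p)}=\av{r^4-p^4},\label{D2}\\
D(\mathsf e,\mathsf f)&\approx\eps^2-\av{rp}^2-\tfrac14\av{(r^2-p^2)^2}.\label{D3}
\end{align}

The sum $D(\wt r,\mathsf f)+D(p,\mathsf e)$ contains terms of weight $6$, so it needs more care. Put $z_j=\frac12(p_j^2+p_{j+1}^2)$. Then $\av{p^2\wt v}=\av{zv}$, and both $p_jp_{j+1}$ and $\frac14(p_j+p_{j+1})^2$ differ from $z_j$ by multiples of $(\nabla p_j)^2$. Moreover, $\wt J^{\wt r}=p+\frac14\nabla\nabla_-p$ and $\av{\wt f\,\wt g}=\av{fg}-\frac14\av{\nabla f\,\nabla g}$. Consequently,
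\begin{align*}
D(\wt r,\mathsf f)&\approx\av{zv-\tfrac16p^4-\tfrac12rv^2-\tfrac12r(1-v)z},\\
D(p,\mathsf e)&\approx\av{vV_0(r)-\tfrac12zv}+\eps\av{V_0(r)} .
\end{align*}
We have $V_0(r)-\frac12rv=\frac1{12}r^3+O(r^4)$ and $v-r+rv=\frac12r^2+O(r^3)$. The terms of weight $6$ therefore cancel in the sum, and
\begin{equation}\label{D4}
D(\wt r,\mathsf f)+D(p,\mathsf e)\approx\av{\tfrac1{12}r^4-\tfrac16p^4+\tfrac14r^2p^2}+\tfrac12\eps\av{r^2}.
\end{equation}

Combining \eqref{D1}--\eqref{D4} and using $\eps\av{r^2+p^2}\approx2\eps^2$, we arrive at
\begin{multline*}
D(\wt r,\mathsf f)+D(p,\mathsf e)-\tfrac18D(p,\mathsf g)-\tfrac16D(\mathsf e,\mathsf f)+\tfrac14\eps D(\wt r,p)\\
\approx\tfrac16\av{r^2p^2}+\tfrac16\av{rp}^2+\tfrac13\eps^2 .
\end{multline*}
The right side is at least $\frac13\mu^8$, while the time average of the left side tends to zero by Lemma~\ref{l:virial}. For small $\eps$, this forces
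\[
\liminf_{T\to\infty}\frac1T\int_0^T\|\nabla u^\flat\|_2\,\dd t\gtrsim\mu^3 .
\]
Since $\|\bar u-u^\flat\|_2\lesssim\mu^6$, Cauchy--Schwarz yields
\[
\liminf_{T\to\infty}\frac1T\int_0^T\sum_k\omega_k^2\,\mc E_k(t)\,\dd t\gtrsim\mu^6 .
\]
By \eqref{packet} with $m=0$ and $m=2$, the modes with $\omega_k<c\mu$ or $\omega_k>\mu/c$ contribute $O(c^2\mu^6)$ to this sum. If $c$ is small, the remaining modes thus carry a time-averaged energy $\gtrsim c^2\mu^4$. Decreasing $c$ once more completes the proof.
\end{proof}

\end{document}
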